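\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Vlasov--Poisson--Dougherty system]{Global Classical Solutions of the Vlasov--Poisson--Dougherty System with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three dimensional Vlasov--Poisson system with the Dougherty, or nonlinear Fokker--Planck, collision operator, whose drift and diffusion are set by the local velocity and temperature of the solution. We construct global classical solutions without any smallness or symmetry assumption, and prove that they are unique for regular data. For a constant collision frequency, or any bounded one, the datum may be any element of the interior of the positive cone of a polynomially weighted $L^\infty$ space. For bounded frequencies that vanish at vacuum, it may be any continuous positive function with enough polynomial decay. To our knowledge, this is new even when the electric field is absent.

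For unbounded frequencies, including the Coulomb frequency $\rho\theta^{-3/2}$, we show that solutions continue as long as the supremum of the frequency is integrable in time. The proofs adapt the argument by which Golding and Henderson excluded tail fattening for the Landau--Coulomb equation.
\end{abstract}

\maketitle

\section{Introduction}

The Vlasov--Poisson--Dougherty system is a standard kinetic description of a collisional plasma. Its unknown is a phase space density $f(t,x,v)\ge0$, defined for $(t,x,v)\in\R^+\times\T^3\times\R^3$, which evolves according to
\begin{equation}\label{eq:vpd}
(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)f=Q_D(f),\qquad
E=-\sigma\nabla_xU,\qquad -\Delta_xU=\rho-\int\rho\dd x .
\end{equation}
The sign $\sigma=1$ corresponds to a plasma, $\sigma=-1$ to gravitation, and $\sigma=0$ to a neutral gas. We allow all three. The mass density, bulk velocity and temperature are given by
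\[
\rho=\int f\dd v,\qquad \rho u=\int vf\dd v,\qquad 3\rho\theta=\int|v-u|^2f\dd v .
\]
If $\mu_f$ is the Maxwellian with these moments, the collision operator has the entropic, divergence and non-divergence forms
\begin{equation}\label{eq:QD}
\begin{split}
Q_D(f)&=\nu\theta\,\nabla_v\cdot\big(\mu_f\nabla_v(f/\mu_f)\big)\\
&=\nu\,\nabla_v\cdot\big(\theta\nabla_vf+(v-u)f\big)\\
&=\nu\big(\theta\Delta_vf+(v-u)\cdot\nabla_vf+3f\big).
\end{split}
\end{equation}
The collision frequency $\nu=\nu(\rho,\theta)$ is a given positive, locally Lipschitz function on $(0,\infty)^2$. The simplest choice is a constant.

This operator goes back to Lenard and Bernstein \cite{LB} and, in the conservative form \eqref{eq:QD}, to Dougherty \cite{Dougherty}. Like the Landau operator, it is a nonlinear diffusion that conserves mass, momentum and energy, satisfies the $H$-theorem, and formally leads to the compressible Euler equations. For these reasons it is a common replacement for the Landau operator in simulations; see \cite{HFJH} and the survey \cite{Villani}.

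Whether \eqref{eq:vpd} has global classical solutions for large data has, as far as we know, remained open, even for $\sigma=0$ and $\nu=1$. For the field-free equation, classical solutions have been built near a Maxwellian \cite{LiaoYang} (see \cite{CHH} for a quantum version), and weak solutions for large data \cite{CHY}. The situation is the same when the temperature is frozen but $u$ is not \cite{Choi,KMT}.

Large classical solutions are known for several neighboring models. Without collisions they are due to Pfaffelmoser \cite{Pfaffelmoser}, Lions and Perthame \cite{LP} and, on the torus, Batt and Rein \cite{BR}. For the linear operator with $u=0$ and $\nu=\theta=1$, they are due to Degond \cite{Degond} in dimensions one and two and to Bouchut \cite{Bouchut} in dimension three. Imbert and Mouhot \cite{IM} and Anceschi and Zhu \cite{AZ} allow $\nu$ to depend on $\rho$, with no field. They keep $u=0$ and $\theta=1$, so that multiples of a fixed Maxwellian are barriers. Among operators with all five conservation laws, the closest results are the well-posedness theorem of Perthame and Pulvirenti for the BGK model \cite{PP} and the recent global regularity theorem of Golding and Henderson for the Landau--Fermi--Dirac equation \cite{GHfd}. Conservation laws and the $H$-theorem are not enough by themselves, since the Landau equation with very hard potentials does form singularities \cite{BCGJVY}.

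The difficulty in \eqref{eq:vpd} is that the coefficients $u$ and $\theta$ are quotients of moments. They become large if $f$ loses decay in $v$, and also if $\rho$ becomes small. Large coefficients in turn can fatten the tail of $f$ and drive particles out of a region. We show that this feedback cannot run away in finite time.

\subsection{Main results}

Fix $m>5$. We call $\fin$ \emph{admissible} if $\fin\in L^\infty_m$ and $\fin$ is bounded below by a positive constant on each compact subset of $\T^3\times\R^3$. A \emph{solution} on $[0,T]$ is a non-negative function
\[
f\in L^\infty(0,T;L^\infty_m)\cap C([0,T];L^2_{x,v}),\qquad \nabla_vf\in L^2_{t,x,v},\qquad \inf_{[0,T]\times\T^3}\rho>0,
\]
that satisfies \eqref{eq:vpd} in the sense of distributions, with $f(0)=\fin$. A solution on a half-open interval is a solution on each of its compact subintervals. We call it \emph{classical} if $f$, $\nabla_vf$, $D_v^2f$ and $(\partial_t+v\cdot\nabla_x)f$ are locally H\"older continuous for $t>0$, so that \eqref{eq:vpd} holds pointwise.

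We need one of two hypotheses, the first on the datum and the second on the frequency:
\begin{align}
&\fin\ge c_0\vv^{-m} &&\text{for some }c_0>0;\tag{A}\label{A}\\
&\nu(\rho,\theta)\le C_0\big(\rho+\rho\theta^{-3/2}\big)^{\alpha} &&\text{for some }C_0>0\text{ and }\alpha\ge \tfrac{2}{m-3}.\tag{B}\label{B}
\end{align}

\begin{theorem}\label{thm:main}
Let $\nu$ be bounded, let $\fin$ be admissible, and assume \eqref{A} or \eqref{B}. Then \eqref{eq:vpd} has a classical solution on $[0,\infty)$ with datum $\fin$. If moreover $m>6$, $\fin\in C^2$, and the derivatives of $\fin$ of order at most two belong to $L^\infty_m$, then there is no other solution.
\end{theorem}

Under \eqref{A}, the theorem covers a constant collision frequency. The data satisfying \eqref{A} are exactly the interior of the cone of non-negative functions in $L^\infty_m$, and they are dense in that cone. Any non-negative Schwartz function satisfies \eqref{A} after $\varepsilon\vv^{-m}$ is added to it.

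Under \eqref{B}, no particular shape of the tail is needed, and every local Maxwellian with continuous fields and positive density and temperature is allowed. Examples are $\nu=\min(\rho,\kappa)$ and
\[
\nu=\frac{\rho}{\theta^{3/2}+\kappa\rho},\qquad \kappa>0 .
\]
The latter is the Coulomb frequency with the temperature floored at the Fermi temperature, in the spirit of transport models for dense plasmas \cite{LeeMore}.

\begin{remark}
Theorem \ref{thm:main} does not cover a constant frequency together with a Gaussian tail. In that case we prove only that a singularity requires the formation of vacuum; see Theorem \ref{thm:continuation}. We also do not obtain bounds that are uniform in time.
\end{remark}

The proof rests on an \emph{a priori} estimate. It also holds under a third hypothesis, this time on the solution:
\begin{equation}\tag{C}\label{C}
\rho(t,x)\ge c_0>0\quad\text{on the whole time interval under consideration.}
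\end{equation}
A \emph{lower profile} for $\fin$ is a positive, decreasing, convex function $\Phi\in C^2([1,\infty))$ with $\fin\ge\Phi(\vv)$. Every admissible datum has one; see Section \ref{ss:notation}.

\begin{proposition}\label{prop:apriori}
Let $f$ be a solution on $[0,T]$, with $\nu$ not necessarily bounded. Let $\Phi$ be a lower profile for $\fin$, and assume \eqref{A}, \eqref{B} or \eqref{C}. Then
\[
\Phi(C\vv)\le f(t,x,v)\le C\vv^{-m}\qquad\text{on }[0,T]\times\T^3\times\R^3 .
\]
The constant $C\ge1$ depends only on $m$, on the constants in the chosen hypothesis, and on upper bounds for $T$, $\|\fin\|_{L^\infty_m}$ and $\int_0^T\|\nu(t)\|_{L^\infty_x}\dd t$.
\end{proposition}

The main idea comes from Golding and Henderson's work on the Landau--Coulomb equation \cite{GH}, since extended with Silvestre \cite{GHS}. They showed that an unweighted bound on $f$ prevents \emph{tail fattening}, that is, loss of decay in $v$. They compare $f$ with a moving barrier and estimate the nonlocal coefficients by means of the barrier itself. This closes because of a count of powers. A density of bounded height whose tail begins at speed $P$ generates a radial diffusivity $O(P^2)$ at that speed, so $P$ obeys a linear differential inequality.

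For \eqref{eq:vpd}, the unweighted bound comes for free from the last line of \eqref{eq:QD}. The count of powers, however, fails for an upper barrier alone, because $\theta$ has $\rho$ in its denominator. We restore it with a lower barrier that moves on the same velocity scale $R(t)$ as the upper one. Under \eqref{A}, the lower barrier gives $\rho\gtrsim R^{3-m}$. The upper barrier shows that the tail still has its initial size beyond $P\approx R\sqrt{\log(eR)}$. The exponent $m$ cancels from the quotient, so $|u|^2+\theta\lesssim P^2$, and we arrive at an Osgood inequality of the form $R'\lesssim R\log(eR)$.

The field has to fit the same count. It has been known since Horst \cite{Horst} that control of $\rho$ in $L^2_x$ would make $E$ linear in $P$. We obtain $\rho\in L^2_{t,x}$ from Serre's compensated integrability \cite{Serre1,Serre2}, combined with the pointwise bound on $f$. That step uses only the conservation laws, so the collisions do not disturb it.

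\subsection{Continuation for unbounded collision frequencies}

When $\nu$ is unbounded, the same estimate yields a continuation criterion.

\begin{theorem}\label{thm:continuation}
Every admissible datum launches a classical solution on some time interval. Let $f$ be a solution on $[0,T_*)$ with admissible datum, where $T_*<\infty$, and assume \eqref{A}, \eqref{B} or \eqref{C}. If
\[
\int_0^{T_*}\|\nu(t)\|_{L^\infty_x}\dd t<\infty,
\]
then $f$ extends past $T_*$ as a classical solution.
\end{theorem}

\begin{corollary}\label{cor:coulomb}
Let $f$ be a solution with admissible datum that cannot be extended past $T_*<\infty$. If $\nu=\rho$, then $\int_0^{T_*}\|\rho\|_{L^\infty_x}\dd t=\infty$. If $\nu=\rho\theta^{-3/2}$, then
\[
\int_0^{T_*}\|\rho\theta^{-3/2}\|_{L^\infty_x}\dd t=\infty,\qquad\text{and hence}\qquad \int_0^{T_*}\|f\|_{L^\infty_{x,v}}\dd t=\infty .
\]
\end{corollary}

The last conclusion is the analogue of the criterion in \cite{GH}. The one before it is stronger and purely hydrodynamic. It involves only $\rho\theta^{-3/2}$, a function of the specific entropy, which smooth Euler flows merely transport.

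\subsection{Organization}

Section \ref{sec:global} derives the results above from Proposition \ref{prop:apriori} and a local theory. Section \ref{sec:coefficients} contains the bounds on the temperature and the field. Section \ref{sec:main} constructs the barriers and proves Proposition \ref{prop:apriori}. Section \ref{sec:local} establishes the local theory.

\subsection{Notation}\label{ss:notation}

We write $\T^3=\R^3/\mathbb Z^3$, $\vv=(1+|v|^2)^{1/2}$, $\|g\|_{L^\infty_m}=\|\vv^mg\|_{L^\infty}$ and $N_0=\|\fin\|_{L^\infty_m}$. The symbol $\lesssim$ hides a constant that depends at most on $m$. The space $L^2_{\rm loc}$ is local in $v$ only. Pointwise inequalities between measurable functions hold almost everywhere.

With $\cT=\partial_t+v\cdot\nabla_x$, we set
\begin{equation}\label{eq:L}
\cL h=\cT h-\nabla_v\cdot\big(a\nabla_vh+(\nu v-b)h\big)
=\cT h-a\Delta_vh-(\nu v-b)\cdot\nabla_vh-3\nu h,
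\end{equation}
where $a$, $\nu$ and $b$ are functions of $(t,x)$. Equation \eqref{eq:vpd} reads $\cL f=0$ with
\begin{equation}\label{eq:coeff}
\nu=\nu(\rho,\theta),\qquad a=\nu\theta,\qquad b=\nu u+E .
\end{equation}

To see that an admissible datum has a lower profile, let $\omega(r)>0$ be its essential infimum over $\{\vv\le r+1\}$. Choose a continuous $\varphi$ with $0<\varphi(s)\le e^{-s}\omega(s)$, and take $\Phi(r)=\int_r^\infty(s-r)\varphi(s)\dd s$. Then $\Phi'<0<\Phi''$ and $\Phi\le\omega$.

\section{Global Existence and Continuation: Theorems \ref{thm:main} and \ref{thm:continuation}}\label{sec:global}

We first record the local theory, which is proved in Section \ref{sec:local}.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item If $\fin\in L^\infty_m$ has a lower profile $\Phi$, there is a solution on $[0,\tau]$, where $\tau>0$ depends only on $m$, $\Phi$, the function $\nu$, and an upper bound for $N_0$.
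\item Every solution on $[0,T]$ is classical on $(0,T)$.
\item If $m>6$, $\fin\in C^2$, and the derivatives of $\fin$ of order at most two lie in $L^\infty_m$, there is at most one solution on $[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $T>0$. Since $\nu$ is bounded, Proposition \ref{prop:apriori} applies with a single constant $C$ to every solution with datum $\fin$ on an interval $[0,T']\subset[0,T]$. Thus $\|f(T')\|_{L^\infty_m}\le C$, and $r\mapsto\Phi(Cr)$ is a lower profile for $f(T')$. By Proposition \ref{prop:local}(1), the solution can be prolonged by a time that does not depend on $T'$. Finitely many steps take us beyond $T$, and $T$ is arbitrary. Regularity and uniqueness are parts (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuation}]
Local existence follows from Proposition \ref{prop:local}. Under the remaining hypotheses, the bounds of Proposition \ref{prop:apriori} are uniform on $[0,T_*)$. Together with \eqref{eq:theta_lower} below, they show that the coefficients \eqref{eq:coeff} are bounded and that $a$ is bounded away from zero. By Lemma \ref{lem:barriers}, the linear equation $\cL f=0$ is uniquely solvable on $[0,T_*]$. Hence $f$ extends continuously in $L^2$ to $t=T_*$, with the same bounds. We restart from $f(T_*)$.
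\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coulomb}]
Both frequencies satisfy \eqref{B} with $\alpha=1$, because $m>5$. The final assertion follows from \eqref{eq:theta_lower}.
\end{proof}

\section{Coefficient Bounds}\label{sec:coefficients}

\subsection{The velocity and the temperature}

In the next two lemmas, $g\ge0$ is a nonzero element of $L^\infty_m(\R^3)$ with moments $\rho$, $u$, $\theta$. We put
\[
V^2=\frac1\rho\int|v|^2g\dd v=|u|^2+3\theta,\qquad \Pi=\int(v-u)\otimes(v-u)\,g\dd v .
\]
Both lemmas are variants of the moment inequalities in \cite{PP}. The first says that a gas whose mean speed lies in the tail must be very dilute.

\begin{lemma}\label{lem:tail}
Let $P\ge2$. Suppose that $g\le K$ everywhere and that $g\le K\vv^{-m}$ for $\vv\ge P$. Then $\rho\lesssim KP^3$. If $V\ge4P$, then
\[
\rho+\rho\theta^{-3/2}\lesssim KV^{3-m}.
\]
\end{lemma}

\begin{proof}
The first bound is immediate. Suppose $V\ge4P$. Splitting the energy at $|v|=V/2$ gives
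\[
\rho V^2\le\tfrac14\rho V^2+K\int_{|v|\ge V/2}|v|^{2-m}\dd v,
\]
so $\rho\lesssim KV^{3-m}$. This finishes the proof when $\theta\ge1$.

Suppose $\theta<1$. Since $V\ge8$, we have $|u|\ge0.9V$ and $\sqrt{6\theta}\le0.4V$. Hence the ball $B_{\sqrt{6\theta}}(u)$ lies in $\{|v|\ge V/2\}$, where $g\lesssim KV^{-m}$. By Chebyshev's inequality, this ball carries at least half of the mass. Therefore $\rho\lesssim K\theta^{3/2}V^{-m}$.
\end{proof}

\begin{lemma}\label{lem:det}
If $g\le K$, then $\rho^5\lesssim K^2\det\Pi$. In particular,
\begin{equation}\label{eq:theta_lower}
\rho\lesssim K\theta^{3/2}\qquad\text{and}\qquad \rho^{5/3}\lesssim K^{2/3}\int|v|^2g\dd v .
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\Pi$ is positive definite, and $q(v)=\rho\,(v-u)\cdot\Pi^{-1}(v-u)$ satisfies $\int qg\dd v=3\rho$. So the ellipsoid $\{q\le6\}$ carries half of the mass. Its volume is a constant times $\rho^{-3/2}(\det\Pi)^{1/2}$, which gives the first claim. Since $\det\Pi\le(\frac13\operatorname{Tr}\Pi)^3=(\rho\theta)^3$, we obtain \eqref{eq:theta_lower}.
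\end{proof}

It follows that, for any solution on $[0,T]$, the pair $(\rho,\theta)$ stays in a compact subset of $(0,\infty)^2$. The coefficients \eqref{eq:coeff} are then bounded, and $a$ is bounded below by a positive constant. Proposition \ref{prop:apriori} makes these bounds quantitative.

\subsection{The field}

The Green function of the torus has gradient $O(|x|^{-2})$. Splitting the convolution at distance $r$ gives $\|E\|_{L^\infty}\lesssim r\|\rho\|_{L^\infty}+r^{-1/2}\|\rho\|_{L^2}$. Optimizing in $r$, we find
\begin{equation}\label{eq:field}
\|E\|_{L^\infty_x}\lesssim\|\rho\|_{L^\infty_x}^{1/3}\|\rho\|_{L^2_x}^{2/3}.
\end{equation}
To bound the last factor we use the following theorem. Here $\operatorname{Div}$ is the row-wise divergence and $\|\cdot\|_{\mathcal M}$ is the total variation.

\begin{theorem}[Serre \cite{Serre1,Serre2}]\label{thm:serre}
Let $\mathsf A$ be an integrable, compactly supported field of symmetric positive semidefinite $n\times n$ matrices on $\R^n$, such that $\operatorname{Div}\mathsf A$ is a finite measure. Then
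\[
\int_{\R^n}(\det\mathsf A)^{\frac1{n-1}}\le c_n\|\operatorname{Div}\mathsf A\|_{\mathcal M}^{\frac n{n-1}}.
\]
\end{theorem}

\begin{lemma}\label{lem:L2}
If $f$ is a solution on $[0,T]$ and $f\le K$, then $\int_0^T\|\rho\|_{L^2_x}^2\dd t\le C$, where $C$ depends only on $m$ and on upper bounds for $T$, $K$ and $N_0$.
\end{lemma}

\begin{proof}
Since $m>5$, we may remove a cutoff in $v$ and test the equation against $1$ and $v$ locally in $x$, and against $|v|^2$ globally in $x$. The collision terms cancel by the definition of $u$ and $\theta$. With $j=\rho u$ and $\mathcal E=\iint|v|^2f\dd v\dd x$, we get
\begin{equation}\label{eq:balance}
\partial_t\rho+\nabla_x\cdot j=0,\qquad
\partial_tj+\nabla_x\cdot\int v\otimes v\,f\dd v=\rho E,\qquad
\mathcal E'=2\int E\cdot j\dd x .
\end{equation}
The first equation shows that mass is conserved and that $\frac{\rm d}{{\rm d}t}\|\nabla U\|_{L^2}^2=2\int\nabla U\cdot j\dd x$. Hence $\mathcal E+\sigma\|\nabla U\|_{L^2}^2$ is constant. By the Sobolev inequality and \eqref{eq:theta_lower},
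\[
\|\nabla U\|_{L^2}^2\lesssim\|\rho\|_{L^{6/5}}^2\le\|\rho\|_{L^1}^{7/6}\|\rho\|_{L^{5/3}}^{5/6}\le C\mathcal E^{1/2}.
\]
Thus $\mathcal E\le C$ for each value of $\sigma$. It follows that $\|\rho\|_{L^{5/3}}\le C$ and
\[
\|\rho E\|_{L^1_x}\le\|\rho\|_{L^{5/3}}\|E\|_{L^{5/2}}\lesssim\|\rho\|_{L^{5/3}}^2\le C .
\]

Now consider the $4\times4$ matrix $\mathsf S=\int(1,v)\otimes(1,v)f\dd v$, extended periodically in $x$. By \eqref{eq:balance}, $\operatorname{Div}_{t,x}\mathsf S=(0,\rho E)$. Taking a Schur complement and using Lemma \ref{lem:det}, we find
\[
\det\mathsf S=\rho\det\Pi\gtrsim K^{-2}\rho^6 .
\]
Fix $0\le\zeta\in C_c^\infty(\R^3)$ with $\zeta=1$ on $[0,1]^3$, and set $\mathsf A=\mathbf 1_{(0,T)}(t)\zeta(x)\mathsf S$. Then
\[
\operatorname{Div}\mathsf A=\zeta\,(\rho,j)\,(\delta_{t=0}-\delta_{t=T})+\mathbf 1_{(0,T)}\big[\mathsf S\,(0,\nabla\zeta)+\zeta\,(0,\rho E)\big].
\]
The bounds on the mass, on $\mathcal E$ and on $\rho E$ give $\|\operatorname{Div}\mathsf A\|_{\mathcal M}\le C$. Theorem \ref{thm:serre} with $n=4$ concludes the proof.
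\end{proof}

\section{Main Computation}\label{sec:main}

Proposition \ref{prop:apriori} follows from a two-sided estimate for the linear operator \eqref{eq:L}. We call $(a,\nu,b)$ \emph{allowed} if these functions are bounded and measurable on $(0,T)\times\T^3$, with $\nu\ge0$ and $\inf a>0$. Let $\bar a(t)$, $\bar\nu(t)$ and $\bar b(t)$ be their norms in $L^\infty_x$. Define $\Gamma$, $R$ and $P$ by
\begin{equation}\label{eq:R}
\Gamma(t)=\int_0^t\bar\nu\dd s,\qquad R'=\frac{\bar a}{R}+\bar b,\quad R(0)=1,\qquad P=64m\,R\sqrt{\log(eR)} .
\end{equation}
The quantity $R(t)$ measures how far the diffusion and the force $b$ can have displaced a velocity by time $t$.

\begin{lemma}\label{lem:barriers}
Let $(a,\nu,b)$ be allowed, and let $\fin\in L^\infty_m$ be non-negative. The problem $\cL f=0$, $f(0)=\fin$ has a unique weak solution $f\in L^2_{t,x}H^1_v$. Its norm in this space is bounded in terms of $N_0$, $T$, $\inf a$ and $\sup\nu$. Moreover, $f\in C([0,T];L^2_{x,v})$ and
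\begin{equation}\label{eq:upper}
0\le f\le e^{3\Gamma}N_0\quad\text{everywhere},\qquad
f\le2^{m+1}e^{3\Gamma}N_0\vv^{-m}\quad\text{for }\vv\ge P .
\end{equation}
If $\Phi$ is a lower profile for $\fin$, then
\begin{equation}\label{eq:lower}
f\ge\Phi\big(e^{\Gamma}(|v|+4R)\big).
\end{equation}
\end{lemma}

Note that the amplitudes in \eqref{eq:upper} and \eqref{eq:lower} do not depend on $a$ and $b$. These coefficients enter only through the scale $R$. We first use the lemma and then prove it.

\subsection{Proof of Proposition \ref{prop:apriori}}

Below, $C$ depends only on the quantities listed in the proposition. We apply Lemma \ref{lem:barriers} with the coefficients \eqref{eq:coeff}. By \eqref{eq:upper}, each $f(t,x,\cdot)$ satisfies the hypotheses of Lemma \ref{lem:tail} with $P=P(t)$ and $K=2^{m+1}e^{3\Gamma(T)}N_0\le C$.

We claim that
\begin{equation}\label{eq:claim}
\nu V^2\le C(1+\bar\nu)P^2 .
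\end{equation}
This is clear where $V<4P$. Where $V\ge4P$, Lemma \ref{lem:tail} gives
\begin{equation}\label{eq:dilute}
\rho+\rho\theta^{-3/2}\le CV^{3-m}.
\end{equation}
Under \eqref{A}, the function $c_0r^{-m}$ is a lower profile. Integrating \eqref{eq:lower} for this profile over $|v|\le R$, we find
\[
\rho\ge C^{-1}R^{3-m}\ge C^{-1}P^{3-m}.
\]
Under \eqref{C}, the bound $\rho\ge C^{-1}P^{3-m}$ is trivial. In both cases \eqref{eq:dilute} forces $V\le CP$. Under \eqref{B}, we instead get $\nu V^2\le CV^{2-\alpha(m-3)}\le C$. This proves \eqref{eq:claim}.

By \eqref{eq:claim},
\[
\bar a\le C(1+\bar\nu)P^2\qquad\text{and}\qquad \nu|u|\le(\bar\nu\,\nu V^2)^{1/2}\le C(1+\bar\nu)P .
\]
Since $\rho\le CP^3$, the estimate \eqref{eq:field} gives $\|E\|_{L^\infty_x}\le C\|\rho\|_{L^2_x}^{2/3}P$. We insert these three bounds into \eqref{eq:R}. Both $P$ and $P^2/R$ are at most $CR\log(eR)$, so
\[
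R'\le C\Big(1+\bar\nu+\|\rho\|_{L^2_x}^{2/3}\Big)R\log(eR).
\]
Lemma \ref{lem:L2} controls the time integral of the factor in parentheses. Hence $\log\log(eR(T))\le C$. Thus $R$ and $P$ are bounded by $C$ on $[0,T]$, and the proposition follows from \eqref{eq:upper} and \eqref{eq:lower}. \qed

\subsection{An energy inequality}

As in \cite{GH}, we compare a solution with a barrier through an $L^2$ estimate for the positive part of their difference. The version below will also be used for uniqueness.

\begin{lemma}\label{lem:energy}
Let $(a,\nu,b)$ be allowed and let $k\ge0$. Suppose that $h,\nabla_vh,H\in L^2_{\rm loc}$, that $\vv^kh_+$ and $\vv^kG$ lie in $L^2_{t,x,v}$, and that
\[
\cL h=\nabla_v\cdot G+H,\qquad H\le0 .
\]
Then $h\in C([0,T];L^2_{\rm loc})$ and
\[
\|\vv^kh_+(t)\|_{L^2}^2\le\|\vv^kh_+(0)\|_{L^2}^2+C\int_0^t\Big(\|\vv^kh_+\|_{L^2}^2+\|\vv^kG\|_{L^2}^2\Big)\dd s ,
\]
where $C$ depends on $k$ and on the bounds for the coefficients.
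\end{lemma}

\begin{proof}
Let $w=\chi(v/n)\vv^k$, where $0\le\chi\le1$ is a smooth cutoff equal to one near the origin. Then $|\nabla w|\le C\vv^{k-1}$, uniformly in $n\ge1$. We have $wh\in L^2_{t,x}H^1_v$ and $\cT(wh)\in L^2_{t,x}H^{-1}_v$. Mollification in $(t,x)$ commutes with $\cT$, and the usual argument (see \cite[Appendix]{Degond}) gives continuity in time and justifies testing with $w^2h_+$. The result is
\[
\frac12\frac{\rm d}{{\rm d}t}\iint w^2h_+^2\le-\iint\big(a\nabla_vh+(\nu v-b)h+G\big)\cdot\nabla_v(w^2h_+).
\]
The diffusion contributes at most $\iint\big(-\frac a2w^2|\nabla_vh_+|^2+2a|\nabla w|^2h_+^2\big)$. After an integration by parts, the drift contributes
\[
\iint\Big(\tfrac32\nu w^2-\tfrac12(\nu v-b)\cdot\nabla w^2\Big)h_+^2\le C\iint\vv^{2k}h_+^2 .
\]
The term with $G$ is at most $\iint\big(\frac a2w^2|\nabla_vh_+|^2+C\vv^{2k}(|G|^2+h_+^2)\big)$. We add these bounds, integrate in time, and let $n\to\infty$.
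\end{proof}

Take $k=0$ and $G=0$. By Gr\"onwall's inequality, if $\cL h\le0$, $h_+\in L^2$ and $h(0)\le0$, then $h\le0$. We refer to this as the comparison principle.

\subsection{Proof of Lemma \ref{lem:barriers}}

For $\varphi\in C_c^\infty([0,T)\times\T^3\times\R^3)$, the quadratic form of $\cL+\lambda$ in the weak formulation is
\[
\tfrac12\|\varphi(0)\|_{L^2}^2+\iiint\Big(\big(\lambda-\tfrac32\nu\big)\varphi^2+a|\nabla_v\varphi|^2\Big).
\]
It is coercive for $\lambda=1+\frac32\sup\nu$. J.-L. Lions' version of the Lax--Milgram theorem \cite{Lions}, applied to $e^{-\lambda t}f$ as in \cite[Appendix]{Degond}, gives a weak solution with the stated bound. The comparison principle gives uniqueness and $f\ge0$. Since $\cL(e^{3\Gamma}N_0)\ge0$, it also gives $f\le e^{3\Gamma}N_0$. Continuity in $L^2$ will follow from Lemma \ref{lem:energy} and the decay in \eqref{eq:upper}.

\medskip\noindent\textbf{The upper barrier.}
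Fix a time $t_1$, write $R_1=R(t_1)$, and fix $y\ge P(t_1)$. Define
\[
\lambda=\frac{y}{4R_1^2},\qquad r(t)=\frac y2+\int_0^t(\lambda\bar a+\bar b)\dd s,\qquad \eta=e^{-\lambda(\vv-r(t))},\qquad
\psi=e^{3\Gamma}N_0\big[(y/2)^{-m}+\eta\big].
\]
We have
\[
\partial_t\eta=(\lambda^2\bar a+\lambda\bar b)\eta,\qquad \Delta_v\eta\le\lambda^2\eta,\qquad |\nabla_v\eta|\le\lambda\eta,\qquad v\cdot\nabla_v\eta\le0 .
\]
Hence $\cL\psi\ge0$. At $t=0$, the term $\eta$ ensures that $\psi\ge\fin$ for $\vv\le y/2$, and the constant term does so for $\vv\ge y/2$. By comparison, $f\le\psi$.

By \eqref{eq:R}, $\int_0^{t_1}\bar a\le R_1^2/2$ and $\int_0^{t_1}\bar b\le R_1\le y/4$. So $r(t_1)\le7y/8$, and
\[
f(t_1,x,v)\le e^{3\Gamma(t_1)}N_0\Big[2^my^{-m}+\exp\Big(-\frac{y^2}{32R_1^2}\Big)\Big]\qquad\text{for }\vv\ge y .
\]
The number $s=y/R_1$ is at least $64m\sqrt{\log(eR_1)}$. Therefore $s^2/64\ge m\log R_1$ and $s^2/64\ge ms\ge m\log s$. Adding these inequalities shows that the exponential above is at most $y^{-m}$. Letting $y$ run through a countable dense set gives the second bound in \eqref{eq:upper}.

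\medskip\noindent\textbf{The lower barrier.}
Let
\[
Z=e^{\Gamma}\Big(\sqrt{R^2+|v|^2}+3R\Big),\qquad \psi=\Phi(Z).
\]
Then
\[
\partial_tZ\ge e^\Gamma(\bar\nu|v|+3R'),\qquad |\nabla_vZ|\le e^\Gamma,\qquad \Delta_vZ\le\frac{3e^\Gamma}R .
\]
Using \eqref{eq:R}, we deduce that
\[
\partial_tZ-a\Delta_vZ-(\nu v-b)\cdot\nabla_vZ\ge e^\Gamma\Big(3R'-\frac{3\bar a}R-\bar b\Big)\ge0 .
\]
Since $\Phi'\le0\le\Phi''$, it follows that
\[
\cL\psi=\Phi'(Z)\big[\partial_tZ-a\Delta_vZ-(\nu v-b)\cdot\nabla_vZ\big]-a\Phi''(Z)|\nabla_vZ|^2-3\nu\psi\le0 .
\]
Moreover $Z\ge\vv$, so $\psi\le\Phi(\vv)\le\fin$. In particular $\psi\in L^2$ and $\psi(0)\le\fin$. The comparison principle gives $f\ge\psi$. As $Z\le e^\Gamma(|v|+4R)$, this proves \eqref{eq:lower}. \qed

\section{The Local Theory: Proposition \ref{prop:local}}\label{sec:local}

Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. All H\"older norms below are Euclidean. We use two interior estimates for the equation
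\begin{equation}\label{eq:model}
\cT g=a(t,x)\Delta_vg+B\cdot\nabla_vg+cg+H\quad\text{in }Q_1,\qquad \Lambda^{-1}\le a\le\Lambda .
\end{equation}

\begin{theorem}\label{thm:interior}
\begin{enumerate}
\item {\rm(\cite{GIMV})} If $|B|,|c|\le\Lambda$, there are $\delta\in(0,1)$ and $C$, depending only on $\Lambda$, such that every bounded weak solution of \eqref{eq:model} with $\nabla_vg\in L^2$ satisfies
\[
\|g\|_{C^\delta(Q_{1/2})}\le C\big(\|g\|_{L^\infty(Q_1)}+\|H\|_{L^\infty(Q_1)}\big).
\]
\item {\rm(\cite{DP,IM})} If $\delta\in(0,1)$ and $a$, $B$, $c$ have norm at most $\Lambda$ in $C^\delta(Q_1)$, then every smooth solution satisfies
\[
\|(\nabla_vg,D_v^2g,\cT g)\|_{C^{\delta/3}(Q_{1/2})}\le C(\Lambda,\delta)\big(\|g\|_{L^\infty(Q_1)}+\|H\|_{C^\delta(Q_1)}\big).
\]
\end{enumerate}
\end{theorem}

Suppose that $\cL f=0$ with allowed coefficients. Given $z_0=(t_0,x_0,v_0)$ and $r\le\langle v_0\rangle^{-1}$, set
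\begin{equation}\label{eq:rescale}
g(t,x,v)=f(t_0+r^2t,\ x_0+r^3x+r^2tv_0,\ v_0+rv).
\end{equation}
If $r^2\le t_0$, then $g$ solves \eqref{eq:model} with $H=0$ and coefficients
\[
a,\qquad B=r\big(\nu(v_0+rv)-b\big),\qquad c=3r^2\nu,
\]
evaluated at the transformed point. These are bounded uniformly in $z_0$ and $r$. The change of variables in $(t,x)$ is uniformly Lipschitz, so the same is true of their H\"older norms whenever $a$, $\nu$ and $b$ are H\"older continuous.

We will use the following stability property twice. Consider a sequence of allowed coefficients with uniform bounds that converges almost everywhere. The solutions given by Lemma \ref{lem:barriers} are bounded in $L^2_{t,x}H^1_v$ and dominated by a multiple of $\vv^{-m}$. By Theorem \ref{thm:interior}(1), they are equicontinuous on compact subsets of $\{t>0\}$. Each limit point solves the limiting equation, whose solution is unique. Hence the solutions converge to it, in $L^1$ and locally uniformly for $t>0$.

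\begin{proof}[Proof of Proposition \ref{prop:local}]
\leavevmode

\medskip\noindent\textbf{Step 1: Existence.}
Let $\mathcal K$ be the set of measurable functions $g$ on $(0,\tau)\times\T^3\times\R^3$ such that
\[
\Phi(2|v|+16)\le g\le8(256m)^mN_0\vv^{-m}.
\]
This is a closed convex subset of $L^1$, and it contains $\fin$. For $g\in\mathcal K$, define $(a,\nu,b)$ by \eqref{eq:coeff}, using the moments and the field of $g$. By \eqref{eq:theta_lower} and \eqref{eq:field}, these coefficients are allowed, with bounds independent of $g$ and $\tau$. Choose $\tau$ so small that $R\le2$ and $e^\Gamma\le2$ on $[0,\tau]$ for all $g\in\mathcal K$. Then $P\le256m$, and the solution $f$ given by Lemma \ref{lem:barriers} belongs to $\mathcal K$.

By Theorem \ref{thm:interior}(1), the map $g\mapsto f$ has relatively compact range in $L^1$. If $g_n\to g$ in $\mathcal K$, then the moments of order at most two and the fields converge in $L^1_{t,x}$. So every subsequence has a further subsequence along which the coefficients converge almost everywhere, and the stability property shows that the map is continuous. Schauder's fixed point theorem gives a solution of \eqref{eq:vpd}.

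\medskip\noindent\textbf{Step 2: Regularity for positive times.}
Let $f$ be a solution on $[0,T]$, and fix $t_1\in(0,T)$. In the rest of the proof, constants may depend on the solutions involved. For $t_0\ge t_1$, apply Theorem \ref{thm:interior}(1) to \eqref{eq:rescale} with $r=\min(\sqrt{t_1},\langle v_0\rangle^{-1})$. This gives
\[
\|g\|_{C^\delta(Q_{1/2})}\le C\langle v_0\rangle^{-m}.
\]
We may decrease $\delta$ so that $4\delta<m-5$.

Let $t_1\le t\le t_0$ and $d=|t-t_0|+|x-x_0|$. In the rescaled variables, the point $(t,x,v_0)$ lies within distance $Cr^{-4}d$ of the origin. If it lies in $Q_{1/2}$ we use the H\"older bound, and otherwise we use $f\le C\vv^{-m}$. In either case,
\begin{equation}\label{eq:holder}
|f(t,x,v_0)-f(t_0,x_0,v_0)|\le C\langle v_0\rangle^{4\delta-m}d^{\delta}.
\end{equation}
The right side is integrable against $\langle v_0\rangle^2$. So the moments of order at most two are H\"older continuous on $[t_1,T]\times\T^3$. The same is then true of $E$, and of $a$, $\nu$ and $b$.

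Now mollify $a$, $\nu$ and $b$ in $(t,x)$, and solve the corresponding linear problems with datum $\fin$. By H\"ormander's theorem \cite{Hormander}, their solutions are smooth for $0<t<T$. They obey Theorem \ref{thm:interior}(2) uniformly on compact sets, and they converge locally uniformly to $f$. Hence $f$ is classical, and the estimate of Theorem \ref{thm:interior}(2) holds for $f$ as well.

\medskip\noindent\textbf{Step 3: A gradient bound up to the initial time.}
Assume the hypotheses of part (3). Steps 3 and 4 follow the approach to uniqueness in \cite{HST}. Extend $f$ to $-1<t<0$ by $f(t,x,v)=\fin(x-tv,v)$. For these times,
\[
\cT f=\Delta_vf+H,\qquad H=-\Delta_vf,\qquad |H|\le C\vv^{-m}.
\]
The extension is continuous in $L^2$ across $t=0$. It is therefore a weak solution on $(-1,T)$ of an equation $\cL f=H\mathbf 1_{t<0}$ with allowed coefficients. So Theorem \ref{thm:interior}(1) applies at every $t_0\ge0$, with $r=\langle v_0\rangle^{-1}$.

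This has two consequences. First, \eqref{eq:holder} holds with $t_1=0$, and $a$, $\nu$, $b$ are H\"older continuous on $[0,T]\times\T^3$. Second, for each $r\le\frac12\langle v_0\rangle^{-1}$, the function \eqref{eq:rescale} satisfies
\[
\|g-f(z_0)\|_{L^\infty(Q_1)}\le C\langle v_0\rangle^{-m}(r\langle v_0\rangle)^\delta .
\]
Take $r=\frac12\min(\sqrt{t_0},\langle v_0\rangle^{-1})$. The function $g-f(z_0)$ solves \eqref{eq:model} with source $3r^2\nu f(z_0)$, whose $C^\delta$ norm is at most $Cr^2\langle v_0\rangle^{-m}$. Theorem \ref{thm:interior}(2) then yields $r|\nabla_vf(z_0)|\le C\langle v_0\rangle^{-m}(r\langle v_0\rangle)^\delta$. Consequently,
\begin{equation}\label{eq:gradient}
|\nabla_vf(t,x,v)|\le C\,t^{(\delta-1)/2}\vv^{1-m}\qquad\text{for }0<t<T .
\end{equation}

\medskip\noindent\textbf{Step 4: Uniqueness.}
Let $f_1$ and $f_2$ be solutions with the same datum, and let $h=f_1-f_2$. If $\cL_1$ is the operator associated with $f_1$, then $\cL_1h=\nabla_v\cdot G$, where
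\[
G=(a_1-a_2)\nabla_vf_2+\big((\nu_1-\nu_2)v-(b_1-b_2)\big)f_2 .
\]
Since $m>6$, we can choose $k$ with $\frac72<k<m-\frac52$.

The lower bound on $k$ implies that the moments of $h$ of order at most two are bounded in $L^2_x$ by $C\|\vv^kh\|_{L^2}$. The same bound holds for $E_1-E_2$. The functions $a$, $\nu$ and $\nu u$ are Lipschitz functions of those moments on the compact set in which the moments range. Hence
\[
\|a_1-a_2\|_{L^2_x}+\|\nu_1-\nu_2\|_{L^2_x}+\|b_1-b_2\|_{L^2_x}\le C\|\vv^kh\|_{L^2}.
\]
The upper bound on $k$ implies that $\vv^{k+1-m}\in L^2(\R^3)$. By \eqref{eq:gradient}, we get
\[
\|\vv^kG\|_{L^2}^2\le C\,t^{\delta-1}\|\vv^kh\|_{L^2}^2 .
\]
Applying Lemma \ref{lem:energy} to $h$ and to $-h$, we obtain
\[
\|\vv^kh(t)\|_{L^2}^2\le C\int_0^t\big(1+s^{\delta-1}\big)\|\vv^kh(s)\|_{L^2}^2\dd s .
\]
The factor $s^{\delta-1}$ is integrable, so Gr\"onwall's inequality gives $h=0$.
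\end{proof}

\end{document}
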